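\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\newterm}{\textsf}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
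\newcommand{\cX}{\mathcal{X}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Db}{\operatorname{D}^{\operatorname{b}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title{Derived Categories of K-Equivalent Noncommutative Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that K-equivalent nonsingular orders on complex threefolds are derived equivalent. This settles, in dimension three, the common extension of the conjectures of Bondal--Orlov, Kawamata, and Van den Bergh, including the cases where no commutative or stacky crepant resolution exists. We also obtain a three-dimensional McKay correspondence with discrete torsion.
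\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1995, Bondal and Orlov found that the simplest flops leave the derived category of coherent sheaves unchanged, and they predicted the same for all flops \cite{BO95}. Bridgeland proved their prediction for threefolds \cite{Bri02}. Chen and Kawamata extended his theorem to terminal singularities \cite{Che02, Kaw02}, and Kawamata conjectured that any birational map which preserves the canonical divisor, a so-called K-equivalence, should preserve the derived category.

Varieties are not the only spaces to which this principle applies. For a finite group $G\subseteq \operatorname{SL}_3(\C)$, Bridgeland, King, and Reid showed that the stack $[\C^3/G]$ is derived equivalent to a crepant resolution of $\C^3/G$ \cite{BKR01}. Kawamata extended his conjecture to orbifolds and proved toric cases of it \cite{Kaw05}; see also \cite{AC05, Kaw18} for threefold stacks. Van den Bergh went in another direction and replaced the resolution by a noncommutative algebra. He conjectured that all crepant resolutions of a given singularity, commutative or not, are derived equivalent \cite{VdB04}. For an affine Gorenstein threefold and endomorphism algebras of reflexive modules, this follows from his own work together with that of Bridgeland, Iyama--Reiten, and Iyama--Wemyss \cite{Bri02, IR08, IW13}.

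All of these spaces are instances of one notion, a normal variety carrying a nonsingular order. The same notion covers twisted sheaves, the orbifolds with discrete torsion of Vafa and Witten \cite{VW95}, and many sheaves of Clifford algebras. Orders have canonical divisors and a minimal model program \cite{CI05, C+17}, so it makes sense to ask Kawamata's question for them.

The theorems above do not answer it. The algebraic ones compare two orders over the same affine center. The geometric ones pass through a commutative crepant model. However, when the Brauer class of the order is nontrivial, such a model need not exist (Example~\ref{ex: Clifford}), and when it does exist the Brauer class need not extend to it (Example~\ref{ex: A5}).

In this paper, we answer the question for all nonsingular orders in dimension three. We build the Fourier--Mukai kernel directly, by extending a Morita equivalence from an open set. No moduli space, classification of singularities, or decomposition into flops is used.

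\subsection{Precise Results}

We work over $\C$, and varieties are integral and quasi-projective.

Let $X$ be a normal variety with function field $K$. An \newterm{order} on $X$ is a torsion-free coherent $\cO_X$-algebra $\cA$ whose generic fiber $A$ is a central simple $K$-algebra. It is \newterm{nonsingular} if, for every point $x \in X$, the stalk $\cA_x$ is a maximal Cohen--Macaulay $\cO_{X,x}$-module and has global dimension $\dim \cO_{X,x}$. If moreover $\dim X = 3$, we call $(X,\cA)$ a \newterm{noncommutative threefold}. We write $\Db(\cA)$ for the bounded derived category of coherent right $\cA$-modules.

A nonsingular order has a ramification index $e_D$ along each prime divisor $D$. Its canonical divisor is
\[
K_X + \Delta_{\cA}, \qquad \Delta_{\cA} := \sum_D \Big(1-\frac{1}{e_D}\Big) D.
\]
Let $(X,\cA)$ and $(X',\cA')$ be noncommutative threefolds which are projective over a variety $B$. They are \newterm{K-equivalent} over $B$ if there is a birational map $X \dashrightarrow X'$ over $B$ with two properties. First, it identifies the Brauer classes of the generic fibers $A$ and $A'$. Second, it is \newterm{crepant}: the pullbacks of $K_X+\Delta_{\cA}$ and $K_{X'}+\Delta_{\cA'}$ to a common resolution are equal.

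The conjectures of Kawamata and Van den Bergh, in dimension three, are both contained in the following.

\begin{question}\label{q: main}
Are K-equivalent noncommutative threefolds derived equivalent?
\end{question}

Our main result is that they always are.

\begin{theorem}[=Theorem~\ref{thm: main}]\label{intro: main}
If $(X,\cA)$ and $(X',\cA')$ are noncommutative threefolds which are K-equivalent over $B$, then there is a $B$-linear equivalence
\[
\Db(\cA) \cong \Db(\cA').
\]
\end{theorem}

Taking $B$ to be a threefold, we find that all projective crepant resolutions of $B$ in a fixed Brauer class are derived equivalent, whether they are commutative, stacky, noncommutative, or a mixture of these. Here $B$ need be neither affine nor Gorenstein. Taking $B$ to be a point gives, for instance, a twisted form of Kawamata's conjecture.

\begin{corollary}[=Corollary~\ref{cor: orbifolds}]
Let $\cX$ and $\cX'$ be K-equivalent projective orbifolds of dimension three, and let $\alpha$ and $\alpha'$ be Brauer classes on them which agree at the generic point. Then $\Db(\cX,\alpha) \cong \Db(\cX',\alpha')$.
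\end{corollary}

One step of the proof is an existence theorem: a nonsingular order can be lifted along a crepant extraction, provided that the Brauer class allows this at the generic point of each exceptional divisor (Theorem~\ref{thm: extraction}). For quotient singularities it reads as follows.

\begin{corollary}[=Corollary~\ref{cor: McKay}]
Let $G \subseteq \operatorname{SL}_3(\C)$ be finite, let $\alpha \in H^2(G,\C^*)$, and let $Y \to \C^3/G$ be a projective crepant birational morphism with $Y$ normal. Then $Y$ carries a nonsingular order $\cB$ of class $\alpha$ with $\Delta_{\cB}=0$ if and only if $\alpha$ is unramified along every exceptional divisor. Every such order is derived equivalent to the twisted skew group algebra $\C[x,y,z] *_\alpha G$.
\end{corollary}

Several of our techniques have precedents. Extending a module by means of its global sections follows Esnault's construction of full sheaves on surfaces \cite{Esn85}, and the torsion pair behind it is a relative of the one in \cite{Bri02}. Proving that a kernel vanishes by comparing its length with the codimension of its support is an idea of Bridgeland and Maciocia \cite{BM02}, as used in \cite{BKR01}. The criterion for essential surjectivity is also modeled on \cite{BKR01}.

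The argument is special to dimension three; see Remark~\ref{rem: dim 4}. We also treat only equalities of canonical divisors, since the corresponding conjecture for inequalities fails for smooth threefolds \cite{ZZ26}.

\subsection{Plan of the Paper}

In Section~\ref{sec: background}, we recall what we need about orders and their derived categories.

In Section~\ref{sec: extension}, we construct a canonical extension of a Morita bimodule to the graph of a crepant map.

In Section~\ref{sec: extraction}, we use this extension to lift nonsingular orders along crepant extractions.

In Section~\ref{sec: main}, we show that the extension is the kernel of an equivalence whenever no divisor is contracted. We then deduce the main theorem and its corollaries, and work through an example.

\section{Background}\label{sec: background}

\subsection{Orders and Their Canonical Bimodules}

Let $X$ be a normal variety with function field $K$. We fix a rational form of top degree and use it to define the canonical divisor of every birational model of $X$. Modules are right modules unless stated otherwise, and functions act centrally on bimodules. We abbreviate maximal Cohen--Macaulay to MCM.

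A \newterm{lattice} in a finite-dimensional $K$-vector space is a coherent subsheaf which spans it. A reflexive lattice is determined by its stalks at prime divisors, and finitely many of these can be changed at will. An order is \newterm{tame} if it is reflexive and its stalk at each prime divisor is hereditary. Nonsingular orders are tame.

Let $(O,\m)$ be the local ring of a prime divisor, and let $\Lambda \subseteq A$ be a hereditary $O$-order with Jacobson radical $J$. We use three facts.
\begin{enumerate}[(H1)]
\item The bimodule $J$ is invertible, and $J^e = \m\Lambda$ for some $e \geq 1$, called the \newterm{ramification index}. After completion, tensoring with $J$ permutes the indecomposable projective modules transitively.
\item Let $\Lambda' \subseteq A'$ be another hereditary order, and let $V$ be an invertible $A$--$A'$-bimodule. Then $V$ contains an invertible $\Lambda$--$\Lambda'$-lattice $T$ if and only if $e=e'$. In that case $JT = TJ'$.
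\item The dual of $\Lambda$ under the reduced trace form is $J^{1-e}$.
\end{enumerate}
The first two follow from the description of complete hereditary orders as stabilizers of periodic lattice chains \cite[\S 39]{Rei75}. The period is $e$ divided by the ramification index of the underlying division algebra, and $T$ is the set of maps from one chain to the other. For the third, put $I = \{a \in A \mid \operatorname{trd}(a\Lambda) \subseteq \m\}$. As the residue characteristic is zero, $I \cap \Lambda = J$. As $J$ is invertible, the socle of the torsion module $A/J$ is $\Lambda/J$. Hence $I=J$, and the dual of $\Lambda$ is $\m^{-1}J$.

The \newterm{canonical bimodule} of a tame order is $\omega_{\cA} := \sHom_{\cO_X}(\cA,\omega_X)$. The reduced trace identifies it with a reflexive lattice in $A$. We denote its reflexive powers by $\omega_{\cA}^{[i]}$, and we drop the brackets when $\omega_{\cA}$ is invertible.

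\begin{lemma}\label{lem: omega}
Let $\cC$ be a tame order on $X$.
\begin{enumerate}[(a)]
\item If $r(K_X+\Delta_{\cC})$ is an integral Cartier divisor, with line bundle $L$, then $\omega_{\cC}^{[r]} = L \otimes \cC$.
\item Let $P$ be a reflexive $\cC$-module which is a progenerator in codimension one, and put $\cB = \sEnd_{\cC}(P)$. Then $\cB$ is tame, $\Delta_{\cB} = \Delta_{\cC}$, and
\[
(\omega_{\cB}P)^{**} = (P\omega_{\cC})^{**}, \qquad \omega_{\cB} = \sHom_{\cC}\big(P,(P\omega_{\cC})^{**}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
All the sheaves involved are reflexive. At prime divisors the statements follow from (H1)--(H3).
\end{proof}

Nonsingular orders are also called homologically homogeneous. The basic result about them is the following.

\begin{theorem}[Stafford--Van den Bergh \cite{SVdB08}, Ingalls--Yasuda \cite{IY}]\label{thm: klt}
If $\cA$ is a nonsingular order on $X$, then $\omega_{\cA}$ is an invertible bimodule, $K_X + \Delta_{\cA}$ is $\Q$-Cartier, and the pair $(X,\Delta_{\cA})$ is Kawamata log terminal. In particular, $X$ is Cohen--Macaulay.
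\end{theorem}

\begin{example}\label{ex: Clifford}
Consider the Clifford algebra over $\C[a,b,c]$ of a general symmetric $3\times 3$ matrix of linear forms, with determinant $f$. It is a nonsingular order over its center, which is the coordinate ring of $X = \{w^2 = f(a,b,c)\}$; see \cite{LB95}. It is Azumaya away from the origin, so its canonical divisor is $K_X$. The origin is a factorial terminal point and is not a quotient singularity. Thus $X$ has no crepant resolution by a smooth variety or by a smooth orbifold.
\end{example}

\subsection{Derived Categories of Orders}

Let $\cB$ be an MCM order on a Cohen--Macaulay threefold $Y$. For $M$ perfect and $M' \in \Db(\cB)$, adjunction gives
\begin{equation}\label{eq: duality}
R\sHom_{\cO_Y}\big(R\sHom_{\cB}(M,M'),\omega_Y\big) \cong R\sHom_{\cB}(M', M \otimes^L_{\cB} \omega_{\cB}).
\end{equation}
If $M$ or $M'$ has proper support, we get Serre duality,
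\begin{equation}\label{eq: Serre}
\Hom^i(M,M')^* \cong \Hom^{3-i}(M', M\otimes^L_{\cB}\omega_{\cB}).
\end{equation}

\begin{lemma}\label{lem: surjective}
Assume that $Y$ is projective over an affine variety. Let $\cD \subseteq \Db(\cB)$ be a nonzero full triangulated subcategory consisting of perfect complexes, whose inclusion has a right adjoint. If every object of $\cD$ has the form $M \otimes^L \omega_{\cB}$ with $M \in \cD$, then $\cD = \Db(\cB)$.
\end{lemma}

\begin{proof}
Let $\cD'$ be the right orthogonal of $\cD$. By \eqref{eq: duality} and Grothendieck duality over the base, $\cD'$ is also left orthogonal to $\cD$. Hence $\Db(\cB) = \cD \oplus \cD'$.

Fix an ample line bundle and decompose $\cB(-n) = M_n \oplus M_n'$ accordingly. Suppose that $\cD' \neq 0$. For $n \gg 0$, a given nonzero complex receives a nonzero map from some shift of $\cB(-n)$, so both $M_n$ and $M_n'$ are nonzero. They are torsion-free, and the generic fiber of $\cB$ is simple. Therefore, for $m \gg n \gg 0$, the sheaf $\sHom_{\cB}(M_m,M_n')$ is a nonzero direct summand of the globally generated sheaf $\cB(m-n)$. It has a nonzero section, which contradicts orthogonality.
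\end{proof}

We also need a form of the acyclicity lemma.

\begin{lemma}\label{lem: acyclicity}
Let $\cC$ be an MCM order on a variety and let $N \in \Db(\cC)$. Suppose that, for each closed point, there is an interval $[a,a+\ell]$ containing the cohomological degrees of $N \otimes^L_{\cC} S$ for all simple left modules $S$ at that point. If $\Supp N$ has codimension greater than $\ell$, then $N=0$.
\end{lemma}

\begin{proof}
By hypothesis, $N$ is locally a complex of projective modules in degrees $[a,a+\ell]$. Localize at a generic point $z$ of $\Supp N$, of codimension $c$. Then $N_z = R\Gamma_z N_z$. Since the terms are MCM, this complex lies in degrees $\geq a+c$. Thus $c \leq \ell$.
\end{proof}

Now let $(X,\cA)$ and $(Y,\cB)$ be noncommutative threefolds. If $S$ is an $\cA$-module of finite length, then $R\sHom_{\cA}(S,\cA)$ is concentrated in degree three. So $S \mapsto S^\vee := \sExt^3_{\cA}(S,\cA)$ is an exact duality between right and left modules of finite length, and it preserves simple modules.

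The order $\cA^{\mathrm{op}} \boxtimes \cB$ on $X \times Y$ is MCM, and its simple modules are the exterior products of simple modules. In particular it has finite global dimension. Let $P$ be a bounded complex of coherent $\cA$--$\cB$-bimodules on $X \times Y$ whose support is proper over both factors. It defines a functor $\Phi_P : \Db(\cA) \to \Db(\cB)$ with a right adjoint $\Psi$, namely
\begin{align*}
\Phi_P(M) &= R\pr_{Y*}(M \otimes^L_{\cA} P),\\
\Psi(M') &= R\pr_{X*}R\sHom_{\cA^{\mathrm{op}}\boxtimes\cB}(P, \omega_{\cA}[3] \boxtimes M').
\end{align*}

The same formulas, with an extra copy of $(X,\cA^{\mathrm{op}})$ as a parameter, give an adjoint pair between bimodules on $X \times X$ and bimodules on $X \times Y$. The left adjoint sends the diagonal bimodule to $P$. Let $N$ be the cone of the unit evaluated on the diagonal bimodule; we call it the \newterm{defect} of $P$. It is a bounded coherent complex on $X \times X$. By base change and the projection formula, the cone of $M \to \Psi\Phi_P(M)$ is $\Phi_N(M)$. Hence $\Phi_P$ is fully faithful if $N=0$, and for simple modules $S,S'$ we have
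\begin{equation}\label{eq: defect}
S' \otimes^L_{\cA} N \otimes^L_{\cA} S^\vee[-3] \cong \operatorname{Cone}\big(\RHom(S,S') \to \RHom(\Phi_P S,\Phi_P S')\big).
\end{equation}

\section{Extensions of Morita Bimodules}\label{sec: extension}

In this section, we fix the following data.
\begin{enumerate}[(i)]
\item A noncommutative threefold $(X,\cA)$, projective over $B$.
\item A normal threefold $Y$, projective over $B$, with a tame order $\cC$ such that $\omega_{\c C}$ is invertible and $K_Y+\Delta_{\cC}$ is $\Q$-Cartier.
\item A crepant birational map $\varphi: (X,\Delta_{\cA}) \dashrightarrow (Y,\Delta_{\cC})$ over $B$, which is an open immersion on $U = X \setminus Z$ for a closed set $Z$ with $\dim Z \leq 1$.
\item An invertible $\cA$--$\cC$-bimodule $T$ on $U$.
\end{enumerate}
We do not assume that $\cC$ is nonsingular.

Let $\Gamma \subseteq X \times Y$ be the closure of the graph of $\varphi$, with projections $p$ and $q$. We have $p^{-1}(U) = q^{-1}(\varphi(U)) \cong U$, and we denote the inclusion of this open set by $j$. A bimodule on $\Gamma$ means a quasi-coherent $p^*\cA$--$q^*\cC$-bimodule. We set
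\[
\cG := j_*T, \qquad G\langle i\rangle := G \otimes_{\cC} \omega_{\cC}^i.
\]

\begin{definition}
A bimodule $G$ is \newterm{negative} if $p_*G\langle i\rangle = 0$ for all $i \in \Z$. It is \newterm{strongly negative} if
\[
H^0\big(p^{-1}(W) \setminus \Sigma,\ G\langle i\rangle\big) = 0
\]
for all $i$, all open sets $W \subseteq X$, and all finite sets $\Sigma$ of closed points.

A coherent bimodule is \newterm{positive} if it has a finite filtration by coherent sub-bimodules with the following property. Over $p^{-1}(W)$, for every affine open $W$, each graded piece is a quotient, as a right module, of a direct sum of modules $q^*\omega_{\cC}^i$. It is \newterm{weakly positive} if such a filtration exists over the sets $p^{-1}(W)\setminus\Sigma$ for some finite $\Sigma$.
\end{definition}

A right linear map $q^*\omega_{\cC}^{-i} \to G$ is a section of $G\langle i\rangle$. Thus every right linear map over $p^{-1}(W)$ from a positive bimodule to a negative one is zero. A strongly negative bimodule has no sections with finite support, so likewise
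\begin{equation}\label{eq: orthogonal}
\Hom_{\cC}\big(P|_{p^{-1}(W)\setminus\Sigma},\ G|_{p^{-1}(W)\setminus\Sigma}\big) = 0
\end{equation}
for all $W$ and $\Sigma$, when $P$ is weakly positive and $G$ is strongly negative.

\begin{proposition}\label{prop: extension}
With the data above, the following hold.
\begin{enumerate}[(a)]
\item There is a positive coherent sub-bimodule $P \subseteq \cG$ such that $\cG/P$ is negative.
\item Suppose that $\Gamma = Y$, and that $p^{-1}(Z)$ is the support of an effective Cartier divisor $F$ such that $-F$ is $p$-ample. Then there is a weakly positive reflexive sub-bimodule $P \subseteq \cG$ such that $\cG/P$ is strongly negative.
\end{enumerate}
In both cases $P|_U = T$, and there is an isomorphism of bimodules
\begin{equation}\label{eq: commute}
\omega_{\cA} \otimes_{\cA} P \cong P \otimes_{\cC} \omega_{\cC}.
\end{equation}
\end{proposition}

\begin{proof}
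We treat both parts together. Words in parentheses apply to (b).

\textbf{Step 1: there is a coherent $P_1 \subseteq \cG$ with (strongly) negative quotient.}

In case (b), put $\tilde\Gamma = Y$. In case (a), $\Gamma$ is dominated by the blowup of $X$ along an ideal cosupported in $Z$ \cite[5.7.12]{RG71}. After multiplying by the ideal of $Z$, we may assume that the cosupport is exactly $Z$. Let $\tilde\Gamma$ be the normalization of this blowup and $F$ its exceptional Cartier divisor. In either case we have a proper map $g:\tilde\Gamma \to \Gamma$, the complement of $F$ is $U$, and $-F$ is ample over $X$.

Extend $T$ to a reflexive bimodule lattice $P_0$ on $\tilde\Gamma$. Each $P_0\langle i\rangle$ is locally a summand of a sum of copies of $P_0$, so it is reflexive. By Lemma~\ref{lem: omega}(a) and crepancy, there is an $r>0$ such that $P_0\langle i+r\rangle$ and $P_0\langle i\rangle$ differ by a line bundle pulled back from $X$. So only $0 \leq i < r$ need be considered.

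The sheaf $P_0\langle i\rangle|_F$ is pure of dimension two. It therefore has a finite filtration whose graded pieces are torsion-free sheaves on integral components $D$ of $F$. Each piece embeds in the direct image of a reflexive sheaf $G'$ on the normalization $D^\nu$. Sections of $G'(kF)$ extend across finite sets, and they are detected on the generic fiber of $D^\nu$ over its image in $X$. That fiber is integral, projective, and of positive dimension, because $\dim Z \leq 1$. Since $-F$ is ample on it, there are no sections for $k \gg 0$.

Write $P_0(*F) = \bigcup_k P_0(kF)$. We have shown that $P_0(*F)/P_0(kF)$ is strongly negative on $\tilde\Gamma$ for $k \gg 0$. Put $P_1 = g_*P_0(kF)$. Then $\cG/P_1$ embeds in $g_*(P_0(*F)/P_0(kF))$, as required.

\textbf{Step 2: construction of $P$.}

Choose $P$ maximal among the (weakly) positive sub-bimodules of $P_1$. Suppose that $\cG/P$ is not (strongly) negative. By Step 1, neither is $G := P_1/P$. So $H := p_*(G\langle i\rangle|_{\Gamma\setminus\Sigma})$ is nonzero for some $i$ and some finite $\Sigma$, with $\Sigma$ empty in case (a). This is a quasi-coherent left $\cA$-module, and the image of
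\[
p^*H \otimes_{\cO_\Gamma} q^*\omega_{\cC}^{-i} \longrightarrow G
\]
on $\Gamma\setminus\Sigma$ is a nonzero sub-bimodule. Extend it to a coherent sub-bimodule of $G$. Its preimage in $P_1$ is (weakly) positive and strictly contains $P$, a contradiction.

\textbf{Step 3: properties of $P$.}

Negative bimodules vanish on $U$, so $P|_U = T$. A nonzero sheaf with support of dimension at most one has nonzero sections off some finite set. Hence in case (b) the subsheaf $P^{**}/P \subseteq \cG/P$ is zero.

By the orthogonality noted before the proposition, $P$ is the smallest sub-bimodule of $\cG$ with (strongly) negative quotient. The exact autoequivalence $\tau(G) = \omega_{\cA}\otimes G \otimes \omega_{\cC}^{-1}$ and its inverse preserve (strong) negativity, by the projection formula. Lemma~\ref{lem: omega}(b) gives $\tau(T) \cong T$, and so $\tau(\cG) \cong \cG$. This isomorphism must carry $\tau(P)$ to $P$, which is \eqref{eq: commute}.
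\end{proof}

\section{Crepant Extractions}\label{sec: extraction}

\begin{theorem}\label{thm: extraction}
Let $(X,\cA)$ be a noncommutative threefold and $\pi: Y \to X$ a projective birational morphism with $Y$ normal. Write $K_Y+\Delta_Y = \pi^*(K_X+\Delta_{\cA})$. Assume that:
\begin{enumerate}[(a)]
\item there is an effective exceptional Cartier divisor $F$ such that $-F$ is $\pi$-ample; and
\item the coefficient in $\Delta_Y$ of each exceptional prime divisor $E$ is $1-1/e$, where $e$ is the ramification index of some hereditary $\cO_{Y,E}$-order in an algebra Brauer equivalent to $A$.
\end{enumerate}
Then there is a nonsingular order $\cB \subseteq A$ on $Y$ with $\Delta_{\cB} = \Delta_Y$ and $\pi_*\cB = \cA$, such that
\[
R\pi_* : \Db(\cB) \longrightarrow \Db(\cA)
\]
is an equivalence.
\end{theorem}

\begin{proof}
Put $Z = \pi(F)$ and $U = X \setminus Z$. Every contracted curve lies in $F$, so $\pi^{-1}(Z) = \Supp F$ and $\pi$ is an isomorphism over $U$. The divisor $\Delta_Y$ is effective by (b). By Theorem~\ref{thm: klt}, the pair $(Y,\Delta_Y)$ is klt, and $Y$ is Cohen--Macaulay.

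\textbf{Step 1: a reference order.}

For a suitable $n$, the algebra $M_n(A)$ contains hereditary orders with all the ramification indices in (b). So there is a tame order $\cC_0$ on $Y$ which equals $M_n(\cA)$ over $U$ and has $\Delta_{\cC_0} = \Delta_Y$. Choose $r$ such that $r(K_Y+\Delta_Y)$ is integral and Cartier, and put
\[
G = \bigoplus_{i=0}^{r-1}\omega_{\cC_0}^{[i]}, \qquad \cC = \sEnd_{\cC_0}(G).
\]
By Lemma~\ref{lem: omega}(a), the module $(G\omega_{\cC_0})^{**}$ is locally isomorphic to $G$. By Lemma~\ref{lem: omega}(b), it follows that $\cC$ is tame, $\Delta_{\cC} = \Delta_Y$, and $\omega_{\cC}$ is invertible. Over $U$ the module $G$ is a progenerator, so there is an invertible $\cA$--$\cC$-bimodule $T$ on $U$.

\textbf{Step 2: the order $\cB$.}

Let $P \subseteq \cG$ be given by Proposition~\ref{prop: extension}(b), with base $X$, and define
\[
\cB := \sEnd_{\cC}(P).
\]
This is a reflexive order in $A$. It contains $\cA$ and agrees with it over $U$. Since $\cA$ is reflexive, $\pi_*\cB = \cA$.

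By \eqref{eq: commute}, the right module $P \otimes \omega_{\cC}$ is locally a summand of a sum of copies of $P$. At a prime divisor, tensoring with $\omega_{\cC}$ permutes the indecomposable projectives of the completed order transitively, by (H1) and (H3). Hence $P$ is a progenerator in codimension one. Lemma~\ref{lem: omega}(b) now shows that $\cB$ is tame with $\Delta_{\cB} = \Delta_Y$, and that
\begin{equation}\label{eq: omega B}
\omega_{\cB} \cong \sHom_{\cC}(P,\omega_{\cA}\otimes_{\cA} P) \cong \omega_{\cA}\otimes_{\cA}\cB
\end{equation}
as $\cA$--$\cB$-bimodules.

The sheaf $\cB(*F)/\cB$ embeds in $\sHom_{\cC}(P,\cG/P)$. From \eqref{eq: orthogonal} and \eqref{eq: omega B} we get, for $W \subseteq X$ open and $\Sigma$ finite,
\begin{equation}\label{eq: no poles}
H^0\big(\pi^{-1}(W)\setminus\Sigma,\ \cB(*F)/\cB\big) = H^0\big(\pi^{-1}(W)\setminus\Sigma,\ \omega_{\cB}(*F)/\omega_{\cB}\big) = 0.
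\end{equation}

\textbf{Step 3: $R\pi_*\cB = \cA$.}

Write $\mathbb D_Y = R\sHom_{\cO_Y}(-,\omega_Y)$, and similarly for $X$. As $\cB$ is reflexive on a threefold, there is a triangle
\begin{equation}\label{eq: triangle}
\omega_{\cB} \longrightarrow \mathbb D_Y\cB \longrightarrow Q[-1],
\end{equation}
where $Q = \sExt^1_{\cO_Y}(\cB,\omega_Y)$ has finite length. Consider
\[
H := \sHom_{\cO_Y}\big(\cB,\ \omega_Y(*F)/\omega_Y\big).
\]
Off $\Supp Q$, this sheaf agrees with $\omega_{\cB}(*F)/\omega_{\cB}$. It has no sections with finite support, because $\omega_Y(*F)/\omega_Y$ has none. So \eqref{eq: no poles} gives $\pi_*H = 0$. By Grothendieck duality,
\[
R\underline{\Gamma}_Z\, \mathbb D_X R\pi_*\cB \cong R\pi_* R\sHom_{\cO_Y}\big(\cB,\ \omega_Y(*F)/\omega_Y\big)[-1],
\]
and we have just shown that this complex lies in degrees $\geq 2$.

Let $z \in Z$ be a point of codimension $d$ in $X$. Then $H^i_z(\mathbb D_X R\pi_*\cB) = 0$ for $i \leq 1$. By local duality, $(R^k\pi_*\cB)_z = 0$ for $k \geq d-1$. Taking $d=3$ shows that $R^k\pi_*\cB = 0$ for $k \geq 2$. Taking $d=2$ shows that $R^1\pi_*\cB$ has finite support.

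On the other hand, \eqref{eq: no poles} gives an injection
\[
R^1\pi_*\cB \hookrightarrow R^1\pi_*\cB(*F) = \cH^2_Z(\cA).
\]
Since $\cA$ is MCM, we have $\cH^{i}_Z(\cA) = 0$ for $i<2$, and therefore $H^0_x(\cH^2_Z(\cA)) = H^2_x(\cA) = 0$ for all closed points $x \in Z$. Thus $R^1\pi_*\cB=0$.

\textbf{Step 4: $\cB$ is MCM.}

By Step 3 and \eqref{eq: omega B}, the complex $R\pi_*\omega_{\cB}$ is concentrated in degree zero. So is $R\pi_*\mathbb D_Y\cB = \mathbb D_X\cA$. Applying $R\pi_*$ to \eqref{eq: triangle} gives $\pi_*Q=0$. Hence $Q=0$.

\textbf{Step 5: the equivalence.}

Let $\Phi = -\otimes^L_{\cA}\cB$ be the left adjoint of $R\pi_*$. It takes values in perfect complexes, and it is fully faithful by Step 3. By \eqref{eq: omega B}, we have $\Phi(M)\otimes^L\omega_{\cB} \cong \Phi(M\otimes\omega_{\cA})$. Whether the counit is an isomorphism can be checked over affine open subsets of $X$, where Lemma~\ref{lem: surjective} applies. So $\Phi$ is an equivalence.

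In particular, every coherent $\cB$-module locally has finite projective dimension. Let $y \in Y$ and let $M$ be an MCM $\cB_y$-module. Then $\operatorname{Ext}^{>0}(M,\omega_{\cB,y}) = 0$. By \eqref{eq: omega B}, the module $\cB_y$ is a summand of a sum of copies of $\omega_{\cB,y}$, so $\operatorname{Ext}^{>0}(M,\cB_y)=0$. As $M$ has finite projective dimension, it is projective. Syzygies of order $\dim\cO_{Y,y}$ are MCM, so $\cB_y$ has global dimension at most $\dim\cO_{Y,y}$. The reverse inequality holds for any MCM order. Hence $\cB$ is nonsingular.
\end{proof}

\section{Derived Equivalence of K-Equivalent Orders}\label{sec: main}

In this section, we answer Question~\ref{q: main}.

\begin{theorem}\label{thm: main}
If $(X,\cA)$ and $(X',\cA')$ are noncommutative threefolds which are K-equivalent over $B$, then there is a $B$-linear equivalence $\Db(\cA) \cong \Db(\cA')$.
\end{theorem}

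\begin{proof}
We use induction on the number of prime divisors of $X'$ which are contracted by $X' \dashrightarrow X$. If there are none, this is Theorem~\ref{thm: no divisor} below.

Otherwise, let $E$ be one of them, and let $e$ be the ramification index of $\cA'$ along $E$. By crepancy, the discrepancy of $E$ over the klt pair $(X,\Delta_{\cA})$ is $1/e-1 \leq 0$. By \cite[Corollary 1.4.3]{BCHM10}, there is a $\Q$-factorial model, projective over $X$, whose only exceptional divisor is $E$. This model is of Fano type over $X$, so by \cite{BCHM10} we may run a $(-E)$-minimal model program over $X$ and pass to the ample model. By the negativity lemma, $E$ is not contracted in this process. We obtain $\pi: Y \to X$ whose only exceptional divisor is $E$, and for which $-E$ is $\pi$-ample.

Hypothesis (a) of Theorem~\ref{thm: extraction} holds for a multiple of $E$. Hypothesis (b) holds because of the stalk of $\cA'$ at $E$. So there is a nonsingular order $\cB$ on $Y$ with $\Db(\cB) \cong \Db(\cA)$. The noncommutative threefolds $(Y,\cB)$ and $(X',\cA')$ are K-equivalent over $B$, and $X' \dashrightarrow Y$ contracts one divisor fewer.
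\end{proof}

\subsection{Maps Which Contract No Divisor}

Let $\varphi: (X,\cA) \dashrightarrow (Y,\cB)$ be a K-equivalence over $B$ which contracts no divisor of $X$. Then $\varphi$ is an open immersion on an open set $U$ whose complement $Z$ has dimension at most one.

By crepancy, $\cA$ and $\cB$ have the same ramification indices on $U$. Choose an invertible bimodule between their generic fibers. By (H2), it contains a reflexive $\cA$--$\cB$-lattice $T$ on $U$ which is invertible in codimension one. After enlarging $Z$, still of dimension at most one, $T$ is invertible. We are now in the setting of Section~\ref{sec: extension}, with $\cC=\cB$. Let $P \subseteq \cG$ be given by Proposition~\ref{prop: extension}(a), and put $\Phi = \Phi_P$. By \eqref{eq: commute},
\begin{equation}\label{eq: Phi omega}
\Phi(M)\otimes\omega_{\cB} \cong \Phi(M\otimes\omega_{\cA}).
\end{equation}

Let $\cF$ be the class of coherent $\cB$-modules $G$ with $H^0(Y,G\otimes\omega_{\cB}^i) = 0$ for all $i$. Let $\cT$ be the class of coherent $\cB$-modules which have a finite filtration by quotients of sums of the modules $\omega_{\cB}^i$. Then $\Hom(\cT,\cF)=0$.

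\begin{lemma}\label{lem: amplitude}
There is a finite set $\Sigma \subseteq Z$ such that, for every simple $\cA$-module $S$ supported at a point $x \in Z$:
\begin{enumerate}[(a)]
\item $\cH^i(\Phi S) = 0$ for $i>0$, and $\cH^0(\Phi S) \in \cT$;
\item $\cH^i(\Phi S) = 0$ for $i<-2$, and $\cH^{-2}(\Phi S) \in \cF$;
\item if $x \notin \Sigma$, then $\cH^i(\Phi S) = 0$ for $i<-1$, and $\cH^{-1}(\Phi S) \in \cF$.
\end{enumerate}
\end{lemma}

\begin{proof}
The complex $S \otimes^L_{\cA} P$ is supported on $\{x\}\times Y$, so pushing it forward to $Y$ is exact. We omit this pushforward from the notation. Then
\[
\Phi S = S\otimes^L_{\cA}P \cong R\sHom_{\cA}(S^\vee,P)[3].
\]

(a) The module $S\otimes_{\cA}P$ is a quotient of $P/\m_xP$. The latter lies in $\cT$, because $P$ is positive and the fiber $p^{-1}(x)$ is a closed subscheme of $Y$.

(b) The local cohomology of $P$ along $p^{-1}(Z)$ is zero in degree zero and equals $\cG/P$ in degree one. So for any coherent left $\cA$-module $\cS$ supported on $Z$,
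\begin{equation}\label{eq: ext}
\sHom_{\cA}(\cS,P) = 0, \qquad \sExt^1_{\cA}(\cS,P) = \sHom_{\cA}(\cS,\cG/P).
\end{equation}
If $\cS$ is a quotient of $\cA$, the last sheaf is a right submodule of the negative bimodule $\cG/P$. Taking $\cS = S^\vee$ proves (b).

(c) Put the isolated points of $Z$ in $\Sigma$. It remains to treat a general point $x$ of an integral curve $C \subseteq Z$. Let $\eta$ be the generic point of $C$, and let $\cS$ be the image of $\cA$ in $\cA_\eta/\operatorname{rad}\cA_\eta$. This is a finite torsion-free $\cO_C$-algebra whose generic fiber is separable. So for general $x$, with local parameter $t$ on $C$, there is an exact sequence
\begin{equation}\label{eq: parameter}
0 \longrightarrow \cS \overset{t}{\longrightarrow} \cS \longrightarrow \cA_x/\operatorname{rad}\cA_x \longrightarrow 0
\end{equation}
near $x$.

The sheaves $\cE^i := \sExt^i_{\cA}(\cS,P)$ are coherent on $C\times Y$, with support proper over $C$. By \eqref{eq: ext}, we have $\cE^0=0$ and $p_*\cE^1 = 0$. For general $x$, generic flatness shows that $t$ acts injectively, near $x$, on $\cE^1$, on $\cE^2$, and on $R^1p_*\cE^1$. The long exact sequence of \eqref{eq: parameter} then gives
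\[
\sExt^i_{\cA}(\cA_x/\operatorname{rad}\cA_x,\ P) =
\begin{cases}
0 & \text{if } i \leq 1,\\
\cE^1/t\cE^1 & \text{if } i = 2,
\end{cases}
\]
and moreover $p_*(\cE^1/t\cE^1)=0$.

Every simple left module at $x$ is a summand of $\cA_x/\operatorname{rad}\cA_x$. So for every simple $S$ at $x$, the complex $\Phi S$ lies in degrees $\geq -1$, and $H^0(Y,\cH^{-1}(\Phi S))=0$. Apply this to the simple modules $S\otimes\omega_{\cA}^i$ and use \eqref{eq: Phi omega} to get $\cH^{-1}(\Phi S)\in\cF$.
\end{proof}

\begin{theorem}\label{thm: no divisor}
The functor $\Phi:\Db(\cA)\to\Db(\cB)$ is an equivalence.
\end{theorem}

\begin{proof}
Let $N$ be the defect of $P$, a complex on the sixfold $X\times X$. We first show that $N=0$.

Let $S$ and $S'$ be simple modules at points $x$ and $x'$. Over $U$, the functor $\Phi$ is a Morita equivalence. It sends modules supported on $Z$ to complexes supported off $\varphi(U)$. So \eqref{eq: defect} vanishes if $x$ or $x'$ lies in $U$, and
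\[
\Supp N \subseteq Z\times Z.
\]

For $x \in Z$, put $\epsilon(x) = 1$ if $x\in\Sigma$ and $\epsilon(x)=0$ otherwise. Since $\Hom(\cT,\cF)=0$, Lemma~\ref{lem: amplitude} gives $\Hom^i(\Phi S,\Phi S') = 0$ for $i<-\epsilon(x')$. By \eqref{eq: Serre} and \eqref{eq: Phi omega}, this group is dual to $\Hom^{3-i}(\Phi S',\Phi(S\otimes\omega_{\cA}))$. Therefore
\[
\Hom^i(\Phi S,\Phi S') = 0 \quad\text{unless}\quad -\epsilon(x') \leq i \leq 3+\epsilon(x).
\]
Also, $\RHom(S,S')$ lies in degrees $[0,3]$ and vanishes for $x\neq x'$. Using \eqref{eq: defect}, we now apply Lemma~\ref{lem: acyclicity} to $N$ three times.

\textbf{Case 1: $x \neq x'$, and neither point is in $\Sigma$.}
On this open set, the complexes \eqref{eq: defect} lie in degrees $[0,3]$, and $\Supp N$ has codimension at least $4$. So $N$ vanishes there.

\textbf{Case 2: the points $x$ and $x'$ are not both in $\Sigma$.}
By Case 1, $\Supp N$ is contained in the union of $\Sigma\times Z$, $Z\times\Sigma$, and the diagonal of $Z$. It thus has codimension at least $5$. If $x \in\Sigma$, the complexes \eqref{eq: defect} lie in degrees $[0,4]$. Otherwise they lie in degrees $[-1,3]$. Both intervals have length $4$, so $N$ vanishes off $\Sigma\times\Sigma$.

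\textbf{Case 3: arbitrary $x$ and $x'$.}
Now $\Supp N$ has codimension $6$, and the complexes \eqref{eq: defect} lie in degrees $[-1,4]$. So $N=0$.

Thus $\Phi$ is fully faithful. Both $\Phi$ and its right adjoint commute with restriction to open subsets of $B$, so to check that the counit is an isomorphism we may assume $B$ affine. Lemma~\ref{lem: surjective} then applies, by \eqref{eq: Phi omega}.
\end{proof}

\begin{remark}\label{rem: dim 4}
In each of the three cases, the codimension exceeds the length by exactly one, and this margin disappears in dimension four. The failure is real. For the Mukai flop of a plane in a fourfold, the construction of Proposition~\ref{prop: extension}(a) gives the structure sheaf of the common blowup, and this kernel does not define an equivalence \cite{Nam03}.
\end{remark}

\subsection{Twisted Orbifolds}

By a \newterm{projective orbifold} we mean a connected smooth separated Deligne--Mumford stack $\cX$ with trivial generic stabilizer and projective coarse space $c:\cX\to X$. Its canonical divisor is the pullback of $K_X+\sum(1-1/m_D)D$, where $m_D$ is the order of the generic stabilizer along $D$. As in \cite{Kaw05}, two orbifolds are K-equivalent if these pairs are crepant birational. A Brauer class means the class of an Azumaya algebra.

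\begin{corollary}\label{cor: orbifolds}
Let $\cX$ and $\cX'$ be K-equivalent projective orbifolds of dimension three, and let $\alpha$ and $\alpha'$ be Brauer classes on them which agree at the generic point. Then $\Db(\cX,\alpha) \cong \Db(\cX',\alpha')$.
\end{corollary}

\begin{proof}
By \cite{EHKV01, Kre09}, there is a vector bundle on $\cX$ whose fiber at each point contains every irreducible representation of the stabilizer. Tensor it with a nonzero $\alpha$-twisted vector bundle. The result is a twisted bundle $G$ whose fibers contain every irreducible twisted representation. Over each affine open subset of $X$, it is a projective generator for twisted sheaves. So $\cA := c_*\sEnd(G)$ is an order of class $\alpha$, and $\operatorname{coh}(\cX,\alpha)\cong\operatorname{coh}(\cA)$.

\'Etale locally on $X$, the sheaf $\cA$ consists of the invariants of a vector bundle on a smooth variety under a finite group. Hence it is MCM. It is nonsingular because $\cX$ is smooth. At a prime divisor $D$ with reduced preimage $\cD$, its radical is $c_*(\sEnd(G)(-\cD))$, so $e_D=m_D$. Do the same for $\cX'$ and apply Theorem~\ref{thm: main}.
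\end{proof}

\begin{corollary}\label{cor: McKay}
Let $G \subseteq \operatorname{SL}_3(\C)$ be finite, let $\alpha \in H^2(G,\C^*)$, and let $Y \to X=\C^3/G$ be a projective crepant birational morphism with $Y$ normal. Then $Y$ carries a nonsingular order $\cB$ of class $\alpha$ with $\Delta_{\cB}=0$ if and only if $\alpha$ is unramified along every exceptional divisor. Every such order is derived equivalent to $\C[x,y,z] *_\alpha G$.
\end{corollary}

\begin{proof}
The algebra $\C[x,y,z]*_\alpha G$ is a nonsingular order on $X$, and it is Azumaya in codimension one. A hereditary order has ramification index one exactly when it is Azumaya. So the condition on $\alpha$ is necessary, and it gives hypothesis (b) of Theorem~\ref{thm: extraction}. Hypothesis (a) follows from the negativity lemma, since $X$ is $\Q$-factorial. The last statement is Theorem~\ref{thm: main}.
\end{proof}

\subsection{An Example}

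\begin{example}\label{ex: A5}
Let $G=A_5\subseteq\operatorname{SO}_3(\C)$ be the icosahedral group, and let $\alpha$ be the class of its double cover in $\operatorname{SL}_2(\C)$. Every nontrivial element of $G$ has age one. By \cite{IR96}, there are therefore four crepant divisors over $X=\C^3/G$, one for each nontrivial conjugacy class. We call them $E_2$, $E_3$, $E_5$, and $E_5'$, according to the order of the element.

The divisor attached to $g$ has inertia group $\langle g\rangle$, and its decomposition group is the centralizer of $g$. As in \cite{Bog87}, the residue of $\alpha$ along it is the character of the centralizer sending $h$ to the commutator of lifts of $g$ and $h$. If $g$ has order $3$ or $5$, the centralizer is cyclic and the residue vanishes. If $g$ has order $2$, the centralizer lifts to the quaternion group and the residue is nonzero.

By Corollary~\ref{cor: McKay}, a projective crepant model $Y\to X$ carries a nonsingular order $\cB$ of class $\alpha$ with $\Delta_{\cB}=0$ precisely when it does not extract $E_2$. For all such models and orders,
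\[
\Db(\cB)\cong\Db(\C[x,y,z]*_\alpha G).
\]
A crepant resolution extracts all four divisors, so none of these models is smooth.

This example also shows that Theorem~\ref{thm: main} needs the hypothesis on Brauer classes. The orders $\C[x,y,z]*G$ and $\C[x,y,z]*_\alpha G$ have the same center and the same canonical divisor. Their Grothendieck groups have ranks $5$ and $4$, which are the numbers of ordinary and of $\alpha$-twisted irreducible representations of $A_5$.
\end{example}

\end{document}
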